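\documentclass[a4paper,11pt,oneside]{amsart}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defin}[thm]{Definition}
\newtheorem*{example*}{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ht}{Ht}
\DeclareMathOperator{\Res}{Res}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
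\newcommand{\OK}{\mathcal{O}_K}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\pfrak}{\mathfrak{p}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[A secondary term in Hilbert's irreducibility theorem]{A secondary term in Hilbert's irreducibility theorem:\\ With an improvement of the square sieve in two variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F(Y,X_1,\ldots,X_n)$ be any polynomial with integer coefficients. We prove that the number of $\bx\in\Z^n\cap[-N,N]^n$ for which the Galois group of $F(Y,\bx)$ differs from the generic one is
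\[c_2N^{n-1/2}+c_3N^{n-2/3}+O\big(N^{n-55/82}(\log N)^{55}\big),\]
with explicit constants $c_2,c_3\geq0$. Over any number field we describe the exceptional specializations up to an error of the same size, and thereby determine exactly when the exponent in Cohen's upper bound is attained. The main new estimate concerns a squarefree polynomial in two variables that is not a polynomial in one linear form: it takes square values at $O(N^{109/82}(\log N)^{55})$ integral points of height at most $N$. This goes below the exponent $4/3$ of the square sieve.
\end{abstract}
\maketitle

\section{Introduction}\label{sec_intro}

Let $K$ be a number field of degree $\kappa$, and let $F(Y,\bX)\in\OK[Y,X_1,\ldots,X_n]$ have total degree at most $D$ and positive degree in $Y$. Write $\Omega_F$ for its splitting field over $K(\bX)$ and $G$ for its Galois group. For $\bx\in\OK^n$, write $G(\bx)$ for the Galois group of $F(Y,\bx)$ over $K$. Hilbert's irreducibility theorem produces many $\bx$ with $G(\bx)\simeq G$. This paper is about the size of the set on which the group changes.

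To measure it, fix an integral basis $\omega_1,\ldots,\omega_\kappa$ of $\OK$, and set $H_K(\sum a_i\omega_i)=(\max|a_i|)^\kappa$ and $\|\bx\|=\max_i H_K(x_i)$. There are $\asymp N^n$ points with $\|\bx\|\leq N$. Define
\[E_F(N)=\#\{\bx\in\OK^n:\ \|\bx\|\leq N,\ G(\bx)\not\simeq G\}.\]
The basic estimate is a theorem of Cohen \cite{Coh81}, whose proof for $n\geq2$ was recently completed by Bonolis, Pierce and Woo \cite[Thm.~1.2]{BPW26}:
\begin{equation}\label{eq_Cohen}
E_F(N)\ll_{n,D,K}\|F\|^{c}N^{n-1/2}\log N .
\end{equation}
Here $\|F\|$ measures the coefficients of $F$ (see \S\ref{sec_notation}). The polynomial $Y^2-X_1$ shows that the exponent cannot be lowered for all $F$ at once. We replace the upper bound by an asymptotic formula with two terms, valid for every $F$.

\begin{thm}\label{thm_Q}
Let $K=\Q$. There are constants $c_2(F),c_3(F)\geq0$ such that for all $N\geq3$,
\[E_F(N)=c_2(F)N^{n-\frac12}+c_3(F)N^{n-\frac23}+O_F\big(N^{n-\frac{55}{82}}(\log N)^{55}\big).\]
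\end{thm}

Note that $55/82=2/3+1/246$. The constants are given explicitly in \S\ref{sec_constants}. They come from particular subfields of $\Omega_F$, which we now describe over an arbitrary number field.

\subsection{Introducing cylindrical extensions and extensions of polynomial type}

\begin{defin}\label{dfn_cyl}
A finite extension $M$ of $K(\bX)$ is {\bf cylindrical} if it is the compositum of $K(\bX)$ with a finite extension of $K(\ell)$, for some nonzero linear form $\ell\in K[\bX]$. It is of {\bf polynomial type} if $M=K(\bX)(u)$ with $R(u)=\ell(\bX)$, for such an $\ell$ and a polynomial $R$ in one variable over $K$ of degree $m\geq2$. In that case $M$ has degree $m$, and we put
\[\cT(M)=\{\bx\in\OK^n:\ \ell(\bx)\in R(K)\},\qquad T(M;N)=\#\{\bx\in\cT(M):\ \|\bx\|\leq N\}.\]
\end{defin}

In the language of \cite[Def.~5.3]{BPW26}, an extension fails to be cylindrical exactly when it is $2$-genuine in every linear coordinate system. The hypersurface $R(u)=\ell(\bX)$ is the normalization of $\A^n$ in $M$, so $\cT(M)$ depends only on the isomorphism class of $M$.

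\begin{thm}\label{thm_K}
Let $K$ be any number field. Let $M_1,\ldots,M_r$ represent the conjugacy classes of subextensions of $\Omega_F/K(\bX)$ that are of polynomial type and have degree $2$ or $3$. Then for all $N\geq3$,
\[E_F(N)=\sum_{i=1}^rT(M_i;N)+O_{F,K}\big(N^{n-\frac{55}{82}}(\log N)^{55}\big).\]
\end{thm}

\begin{cor}\label{cor_trichotomy}
With implied constants depending on $F$ and $K$, the following hold for large $N$.
\begin{enumerate}[(i)]
\item If $\cT(M_i)\neq\emptyset$ for some quadratic $M_i$, then $E_F(N)\asymp N^{n-1/2}$.
\item If not, but $\cT(M_i)\neq\emptyset$ for some cubic $M_i$, then $E_F(N)\asymp N^{n-2/3}$.
\item In all other cases, $E_F(N)\ll N^{n-55/82}(\log N)^{55}$.
\end{enumerate}
\end{cor}

Thus the exponent in \eqref{eq_Cohen} is attained if and only if $\Omega_F$ contains the square root of a polynomial of degree one that takes at least one square value on $\OK^n$. When there are no cylindrical subextensions of small degree, we also control the dependence on $F$.

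\begin{thm}\label{thm_explicit}
Suppose that no subextension of $\Omega_F/K(\bX)$ of degree $2$ or $3$ is both cylindrical and regular over $K$. Then there is a constant $c=c(n,D,K)$ such that for all $N\geq3$,
\[E_F(N)\ll_{n,D,K}N^{n-\frac{55}{82}}\big(\log (N\|F\|)\big)^{c}.\]
\end{thm}

All of these results are unconditional.

\subsection{The strategy}
Galois resolvents reduce the problem to counting integral points that lift to a cover of $\A^n$ of degree $[G:H]$, for each proper subgroup $H$. Covers of degree at least $4$ are negligible by known bounds for curves, and cylindrical covers are governed by Siegel's theorem. What remains are the non-cylindrical covers of degree $2$ and $3$, and by slicing we may take $n=2$.

For double covers of the plane the square sieve gives the exponent $4/3$, which is exactly the size of the secondary term in Theorem \ref{thm_Q}. The main work is to go below it.

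\begin{thm}[Double covers]\label{thm_square}
Let $f\in\OK[X_1,X_2]$ have degree at most $D$. Suppose that $f$ is squarefree in $K[X_1,X_2]$ and is not a polynomial in a single linear form. Then for all $N\geq3$,
\[\#\{\bx\in\OK^2:\ \|\bx\|\leq N,\ f(\bx)\text{ is a square in }K\}\ll_{D,K}N^{\frac{109}{82}}\big(\log(N\|f\|)\big)^{55}.\]
\end{thm}

We sieve with moduli $q$ that are products of up to $110$ primes of size $z=N^{1/82}$. For the largest moduli, Poisson summation leaves a dual sum of length $z^{28}$ in each variable, a little more than $q^{1/4}$, and in this sum we must save a factor $z$. Three steps of $q$-van der Corput differencing achieve this. We arrange them so that the only cancellation needed modulo a prime is a bound for one Gowers norm of the Fourier transform of $\chi(f(\bx))$, where $\chi$ is the quadratic character. We prove this bound for every $f$ in Theorem \ref{thm_square}, however singular the curve $f=0$ may be. Triple covers are easier, and we treat them by the determinant method.

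\begin{example*}
Let $F=(Y^2-X_1)(Y^3-X_2)(Y^2-f(X_1,X_2))$, where $f\in\Z[X_1,X_2]$ is any irreducible polynomial of degree at least $2$. The fields $M_i$ are generated by $\sqrt{X_1}$, $\sqrt{-3X_1}$ and $\sqrt[3]{X_2}$, and
\[E_F(N)=\big(2+\tfrac{2}{\sqrt3}\big)N^{3/2}+4N^{4/3}+O_f\big(N^{109/82}(\log N)^{55}\big).\]
\end{example*}

\begin{rem}[What is not proved]
We do not believe that $55/82$ is optimal. Over $\Q$ we expect a finite expansion $E_F(N)=\sum_{m\geq2}c_mN^{n-1+1/m}+O_{F,\ep}(N^{n-1+\ep})$, with $c_m$ coming from the subextensions of polynomial type and degree $m$. This would require the exponent $1+\ep$ in Theorem \ref{thm_square}. To reach it, our sieve would need square-root cancellation in the dual sums, which we cannot prove.
\end{rem}

\subsection{Outline of the paper}
In \S\ref{sec_prelim} we discuss earlier work and collect the results that we quote. In \S\ref{sec_reduction} we deduce Theorems \ref{thm_Q}, \ref{thm_K} and \ref{thm_explicit} and Corollary \ref{cor_trichotomy} from the estimates for covers of the plane. The complete sums are studied in \S\ref{sec_complete}, and Theorem \ref{thm_square} is proved in \S\ref{sec_sieve}. Triple covers are treated in \S\ref{sec_cubic}.

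\subsection{Notation and terminology}\label{sec_notation}
For a polynomial $P$ over $\OK$, we let $\|P\|$ be the maximum of $3$ and the heights $H_K$ of its coefficients. (In \cite{BPW26} the norms of the coefficients are used instead. The conventions are comparable over $\Q$, but not over fields with infinitely many units.) If $P\in\OK[Y,\bX]$ is monic in $Y$, we set
\[\cN(P;N)=\#\{\bx\in\OK^n:\ \|\bx\|\leq N,\ P(Y,\bx)\text{ has a root in }K\}.\]
If $P$ is also irreducible, we call it cylindrical when $K(\bX)[Y]/(P)$ is. This field is regular over $K$ exactly when $P$ is absolutely irreducible.

We write $\Nm$ for the absolute norm, $\E$ for the average over a finite set, and $e(t)=e^{2\pi it}$. Always $N\geq 3$. Implied constants may depend on $n$, $D$, $K$ and the integral basis, and any further dependence is indicated.

\section{Previous literature and preliminaries}\label{sec_prelim}

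\subsection{Earlier bounds for $E_F(N)$}
Zywina \cite{Zyw10} and Castillo and Dietmann \cite{CD17} refined \eqref{eq_Cohen} by taking the subgroups of $G$ into account. Over $\Q$, the latter bound the number of $\bx$ with group $H$ by $O_{F,\ep}(N^{n-1+1/[G:H]+\ep})$. This does not improve the exponent $n-1/2$ when $G$ has a subgroup of index $2$, as a symmetric group does. Polylogarithmic dependence on $\|F\|$ was obtained over global fields by Paredes and Sasyk \cite{PS24} for $n=1$, and for reducible specializations in several variables by Cluckers, D\`ebes, Hendel, Nguyen and Vermeulen \cite{CDHNV}. For $n=1$, the true order of $E_F(N)$ follows from Siegel's theorem \cite[\S9.7]{Ser97}, so our results are new only for $n\geq2$.

\subsection{Relation to thin sets of type II}
Bounds for $\cN(P;N)$ have been sought mainly through Heath-Brown's square sieve \cite{HB84} and its descendants, as in \cite{Mun09,HBP12}; see the survey \cite{BPWsur}. The closest results to ours are due to Bonolis, Pierce and Woo \cite{BPW25} and to Bonolis, Santens and Woo \cite{BSW26}. They work over $\Q$ and obtain the exponent $n-1+1/(n+1)+\ep$, for generic classes of polynomials that depend on all $n$ variables in every coordinate system. For $n=2$ this is $4/3+\ep$. For $n\geq3$ it is smaller than our error exponent, but a theorem about all $F$ must also include covers that depend on only two linear forms.

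By the determinant method, Buggenhout, Cluckers, Salberger, Santens and Vermeulen \cite{BCSSV} obtain, up to logarithms, the exponent $n-1$ for covers of degree $d\geq4$ and $n-2+2/\sqrt d$ for $d=2,3$. They assume that a weighted leading form of $P$ is absolutely irreducible. For double covers of the plane their exponent is $\sqrt2$. For $d=3$ their bound is sharper than the one in \S\ref{sec_cubic}, but we need to dispense with the hypothesis on the leading form.

Our proof of Theorem \ref{thm_square} builds on several known ideas. Composite sieving moduli were combined with the $q$-van der Corput method of \cite{HB78,GR90} by Pierce \cite{Pie06}, and by Heath-Brown and Pierce \cite{HBP12} for smooth cyclic covers in many variables. Completing a sum first and then differencing repeatedly was used by Irving \cite{Irv15}. The saving we obtain corresponds to the exponent pair $(1/30,13/15)$; for trace functions of one variable such pairs were developed by Wu and Xi \cite{WX21}. We also rely on the work of Fouvry, Kowalski and Michel on Gowers norms \cite{FKM13}.

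\subsection{Useful lemmas}
We use two standard facts without comment. A nonzero polynomial of bounded degree vanishes at $O(N^{n-1})$ points with $\|\bx\|\leq N$, and is nonzero at some point of $\Z^n$ of size $O(1)$. A factor of a polynomial $P$ of bounded degree can be scaled to have coefficients in $\OK$ and size $\|P\|^{O(1)}$; no scaling is needed if both are monic in $Y$ (Gelfond's inequality and Gauss's lemma, \cite[\S1.6]{BG06}).

\begin{lem}[{Noether; \cite[Ch.~V, Thm.~2A]{Sch76}}]\label{lem_Noether}
Given $k$ and $e$, there are finitely many forms over $\Z$ with the following property. They all vanish at the coefficients of a polynomial of degree at most $e$ in $k$ variables, over any field, if and only if the polynomial has degree less than $e$ or is reducible over the algebraic closure.
\end{lem}

\begin{lem}[{\cite[Thm.~1.2]{PS24}}]\label{lem_PS}
If $P\in\OK[Y,X_1]$ is irreducible, of total degree at most $D$, and monic of degree $d$ in $Y$, then $\cN(P;N)\ll(\log\|P\|)^6N^{1/d}$.
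\end{lem}

\begin{lem}[\cite{BCK25}]\label{lem_BCK}
A geometrically irreducible curve of degree $\delta\geq2$ in $\A^2_K$ contains $\ll_K\delta^2N^{1/\delta}(\log N)^{O(1)}$ points $\bx\in\OK^2$ with $\|\bx\|\leq N$.
\end{lem}

\begin{lem}[{Siegel; \cite[\S9.7]{Ser97}}]\label{lem_Siegel}
Let $C\to\A^1$ be a finite map over $K$, where $C$ is a smooth geometrically irreducible curve that is not isomorphic to $\A^1$ over $\overline K$. Then the image of $C(K)$ contains $O_{C,\ep}(N^\ep)$ elements $t\in\OK$ with $H_K(t)\leq N$.
\end{lem}

For a function $T$ on a finite abelian group, put $\Delta_uT(h)=T(h+u)\overline{T(h)}$. The Gowers norms are defined by
\[\|T\|_{U^1}=|\E T|,\qquad\|T\|_{U^{j+1}}^{2^{j+1}}=\E_u\|\Delta_uT\|_{U^j}^{2^j}.\]
We use their basic properties \cite[Ch.~11]{TV06}: the triangle and Gowers--Cauchy--Schwarz inequalities; the identity $\|T\|_{U^2}=\|\widehat T\|_{\ell^4}$, where Fourier coefficients are defined by averages; and, on $\F_p$, the bound $|\E_t\, T(t)e(R(t)/p)|\leq\|T\|_{U^j}$ for polynomials $R$ of degree less than $j$.

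In the next two lemmas $p>5$ is prime, $\chi$ is the quadratic character of $\F_p$ with $\chi(0)=0$, and $\psi$ is a nontrivial additive character. Sheaves are $3$-adic, and the Kummer sheaf $\cL_{\chi(g)}$ is extended by zero across $g=0$. We call a sheaf on $\A^1_{\F_p}$ \emph{bounded} if the dimensions of its stalks, the number of geometric points where it is not lisse, and its Swan conductors are all $O(1)$.

\begin{lem}[{\cite[\S\S6--7]{SFFK23}}]\label{lem_QST}
Let $g,\phi$ be polynomials over $\F_p$ of degree $O(1)$ in $k\leq3$ variables, and let $\mu:\A^k\to\A^1$ be linear. Then each sheaf $R^i\mu_!(\cL_{\chi(g)}\otimes\cL_{\psi(\phi)})$ is bounded, uniformly in $p$.
\end{lem}

By Deligne's theorem \cite{Del80}, this sheaf is mixed of integer weights at most $i$.

\begin{lem}[{Structure theorem of \cite{FKM13}}]\label{lem_FKM}
Let $\varphi$ be the trace function of a bounded, arithmetically semisimple middle-extension sheaf on $\A^1_{\F_p}$ that is pure of weight $0$. Then $\varphi=\varphi_0+\sum_j\beta_j\psi(R_j)$, where $\|\varphi_0\|_{U^5}^{32}\ll1/p$, the sum has $O(1)$ terms, $\beta_j\in\C$, and the $R_j$ are polynomials over $\F_p$ of degree at most $4$.
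\end{lem}

\section{Reduction to covers of the plane}\label{sec_reduction}

In this section we assume Theorem \ref{thm_square}, together with the following result, which is proved in \S\ref{sec_cubic}.

\begin{prop}[Triple covers]\label{prop_cubic}
Let $P\in\OK[Y,X_1,X_2]$ have total degree at most $D$. Suppose that $P$ is monic of degree $3$ in $Y$, absolutely irreducible, and not cylindrical. Then
\[\cN(P;N)\ll N^{1+\frac1{2\sqrt3}}\big(\log(N\|P\|)\big)^{O(1)}.\]
\end{prop}

\subsection{Slicing}
Let $P\in\OK[Y,\bX]$ be absolutely irreducible, of total degree at most $D$, and monic of degree $d\geq2$ in $Y$. Let $M=K(\bX)[Y]/(P)$. By purity, the normalization of $\A^n$ in $M$ is branched along a hypersurface. Let $b\in K[\bX]$ be its squarefree equation. Then $b$ divides $\disc_YP$, and $b$ is nonconstant because $\A^n_{\overline K}$ is simply connected.

\begin{lem}\label{lem_branch}
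The extension $M$ is cylindrical if and only if $b$ is a polynomial in one linear form.
\end{lem}

\begin{proof}
If $M$ is cylindrical, the normalization is the product of a curve with $\A^{n-1}$, so $b\in K[\ell]$. Conversely, suppose $b\in K[\ell]$. The set $b\neq0$ is then $U\times\A^{n-1}$ with $U\subset\A^1$, and it has the same geometric fundamental group as $U$. Hence $M\overline K$ is generated over $\overline K(\bX)$ by the algebraic closure $M'$ of $\overline K(\ell)$ in $M\overline K$. The field $M'$ is stable under $\Gal(\overline K/K)$, so it is spanned over $\overline K$ by $M'\cap M$. Therefore $M$ is the compositum of $K(\bX)$ and $M'\cap M$.
\end{proof}

\begin{lem}\label{lem_slice}
Let $j=1$, or let $j=2$ and suppose that $P$ is not cylindrical. Then
\[\cN(P;N)\ll N^{n-1}+N^{n-j}\max_{P'}\cN(P';O(N)).\]
Here $P'\in\OK[Y,T_1,\ldots,T_j]$ runs over absolutely irreducible polynomials of total degree at most $D$, monic of degree $d$ in $Y$, with $\log\|P'\|\ll\log(N\|P\|)$, and not cylindrical if $j=2$.
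\end{lem}

\begin{proof}
We first find a nonzero polynomial $\Psi(\ba,\bw_1,\ldots,\bw_j)$ of bounded degree such that, whenever $\Psi\neq0$, the $\bw_i$ are independent and the slice $P(Y,\ba+\sum T_i\bw_i)$ is absolutely irreducible, and not cylindrical if $j=2$.

By Bertini's theorem \cite[Thm.~6.3]{Jou83}, the restriction of $P$ to the generic line is absolutely irreducible. So Lemma \ref{lem_Noether} gives a suitable polynomial $\Psi_0(\ba,\bw_1)$ for $j=1$.

For $j=2$, let $b_0$ be the product of the distinct irreducible factors of $\disc_YP$. Let $\Psi_1(\ba,\bw_1)$ be the product of the leading coefficient and the discriminant of $b_0(\ba+T\bw_1)$, viewed as a polynomial in $T$ of degree $\deg b_0$. It is nonzero since $b_0$ is squarefree. Put
\[\Psi_2=\det\begin{pmatrix}\nabla b(\ba)\cdot\bw_1&\nabla b(\ba)\cdot\bw_2\\ \nabla b(\ba+\bw_1)\cdot\bw_1&\nabla b(\ba+\bw_1)\cdot\bw_2\end{pmatrix}.\]
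By Lemma \ref{lem_branch}, the gradients of $b$ at two generic points are independent. The first column is also generically nonzero, so $\Psi_2\not\equiv0$. Take $\Psi=\Psi_0\Psi_1\Psi_2$.

Suppose $\Psi\neq0$. The slice is monic in $Y$ and absolutely irreducible on the line $T_2=0$, so it is absolutely irreducible. The restriction of $b_0$ to the plane is squarefree, so the plane meets $b_0=0$ transversally at a general point of each component of the intersection. A small loop in the plane around a component of $b=0$ is therefore a meridian of the branch divisor, and has nontrivial monodromy. Thus the restriction of $b$ divides the branch equation of the slice. Since $\Psi_2\neq0$, this restriction is not a polynomial in one linear form, and hence neither is any nonzero multiple of it. By Lemma \ref{lem_branch} the slice is not cylindrical.

Now fix $\bw_i\in\Z^n$ of size $O(1)$ for which $\Psi$ is nonzero as a polynomial in $\ba$, and discard the $O(N^{n-1})$ points where it vanishes. The remaining points lie on $O(N^{n-j})$ translates of the span of the $\bw_i$. In each translate take one of them as $\ba$. By Cramer's rule the others have the form $\ba+A^{-1}\sum t_i\bw_i$, where $A$ is a fixed nonzero integer of size $O(1)$, $t_i\in\OK$ and $H_K(t_i)\ll N$. We take $P'=A^{Dd}P(A^{-D}Y,\ba+A^{-1}\sum T_i\bw_i)$.
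\end{proof}

\begin{prop}\label{prop_covers}
With $P$ as above and $\Lambda=\log(N\|P\|)$,
\[\cN(P;N)\ll\begin{cases}N^{n-55/82}\Lambda^{55}&\text{if $d=2$ and $P$ is not cylindrical,}\\ N^{n-1+1/(2\sqrt3)}\Lambda^{O(1)}&\text{if $d=3$ and $P$ is not cylindrical,}\\ N^{n-3/4}\Lambda^{6}&\text{if $d\geq4$.}\end{cases}\]
\end{prop}

\begin{proof}
For $d\geq4$, use Lemma \ref{lem_slice} with $j=1$ and Lemma \ref{lem_PS}. For $d=3$, use $j=2$ and Proposition \ref{prop_cubic}. For $d=2$, use $j=2$ and write $\disc_YP'=fg^2$, with $g\in K[T_1,T_2]$ and $f\in\OK[T_1,T_2]$ squarefree over $K$, $\log\|f\|\ll\Lambda$. Then $f$ is not a polynomial in one linear form. If $P'$ has a root over a point where $g\neq0$, then $f$ is a square there, so Theorem \ref{thm_square} applies.
\end{proof}

Since $1-1/(2\sqrt3)>0.71>55/82$, the first case has the largest exponent.

\subsection{Deduction of Theorems \ref{thm_K} and \ref{thm_explicit}}
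We use Galois resolvents, as in \cite{CD17}. Let $a(\bX)$ be the leading coefficient of $F$ in $Y$, and let $y_1,y_2,\ldots$ be the roots of $F$ multiplied by $a$. They are integral over $\OK[\bX]$. Some combination $\xi=\sum c_iy_i$ with bounded integers $c_i$ generates $\Omega_F$. For a subgroup $H\leq G$, the polynomials $\prod_{\sigma\in\tau H}(Z-\sigma\xi)$ are distinct for distinct cosets $\tau H$. So for a suitable bounded integer $c$, the element $\xi_H=\prod_{\sigma\in H}(c-\sigma\xi)$ generates $\Omega_F^H$.

Let $P_H\in\OK[Y,\bX]$ be the minimal polynomial of $\xi_H$. It is monic of degree $[G:H]$ in $Y$. It divides the product of the expressions obtained from $Y-\xi_H$ by permuting the $y_i$ in all ways, so it has bounded degree and $\log\|P_H\|\ll\log\|F\|$.

All but $O(N^{n-1})$ points $\bx$ satisfy $a(\bx)\prod_H\disc_YP_H(\bx)\neq0$. For these, $G(\bx)$ is identified with a decomposition group in $G$, and it acts on the roots of $P_H(Y,\bx)$ as it does on $G/H$ (see \cite[\S9.2]{Ser97}). So $P_H(Y,\bx)$ has a root in $K$ if and only if $G(\bx)$ lies in a conjugate of $H$. Such a root is a smooth $K$-point of $P_H=0$, so it can exist only if $P_H$ is absolutely irreducible.

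Put $\Lambda=\log(N\|F\|)$. By Proposition \ref{prop_covers}, there are $O(N^{n-3/4}\Lambda^6)$ points with $[G:G(\bx)]\geq4$. These include all points for which $G(\bx)$ is properly contained in a subgroup of index $2$ or $3$. Hence
\begin{equation}\label{eq_decomp}
E_F(N)=\sum_H\cN(P_H;N)+O(N^{n-3/4}\Lambda^6),
\end{equation}
where $H$ runs over the conjugacy classes of subgroups of index $2$ or $3$ with $\Omega_F^H$ regular over $K$. Proposition \ref{prop_covers} bounds the terms that are not cylindrical. This proves Theorem \ref{thm_explicit}.

Now let $M=\Omega_F^H$ be cylindrical, with $\ell\in\OK[\bX]$. The normalization of $\A^n$ in $M$ is the pullback by $\ell$ of a finite map $C\to\A^1$, with $C$ smooth and geometrically irreducible. For $\bx$ as above, $P_H(Y,\bx)$ has a root in $K$ exactly when $\ell(\bx)$ lifts to $C(K)$. Each value of $\ell$ is taken $O(N^{n-1})$ times. So Lemma \ref{lem_Siegel} gives $\cN(P_H;N)\ll_{F,\ep}N^{n-1+\ep}$, unless $C\simeq\A^1$ over $\overline K$. In that case the unique point at infinity of $C$ is rational, so $C\simeq\A^1$ over $K$. Then $M$ is of polynomial type, and $\cN(P_H;N)=T(M;N)+O(N^{n-1})$. This proves Theorem \ref{thm_K}. \qed

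\subsection{The main terms}\label{sec_constants}
Let $M$ be of polynomial type, given by $R(u)=\ell(\bX)$ with $\deg R=m\in\{2,3\}$. In this subsection implied constants may depend on $R$ and $\ell$.

\begin{proof}[Deduction of Corollary \ref{cor_trichotomy}]
It suffices to show that $T(M;N)\asymp N^{n-1+1/m}$ if $\cT(M)\neq\emptyset$. Any solution of $R(u)=\ell(\bx)$ with $\|\bx\|\leq N$ has bounded denominator and conjugates $O(N^{1/(m\kappa)})$. This gives the upper bound.

For the lower bound, suppose $R(u_0)=\ell(\bx_0)$, and suppose that $X_1$ occurs in $\ell$. For a sufficiently divisible integer $A\geq1$, every choice of $u\in u_0+A\OK$ and $x_i\in x_{0,i}+A\OK$ ($i\geq2$) determines an $x_1\in\OK$ with $R(u)=\ell(\bx)$. There are $\gg N^{n-1+1/m}$ choices with $\|\bx\|\leq N$, and each $\bx$ arises at most $m$ times.
\end{proof}

\begin{proof}[Deduction of Theorem \ref{thm_Q}]
Let $K=\Q$. Scale $R$ and $\ell$ so that $\ell$ has coprime integer coefficients, and let $\lambda$ be the leading coefficient of $R$. The set $\{u\in\Q:R(u)\in\Z\}$ is a finite union of arithmetic progressions; let $\rho\geq0$ be its number of points per unit length. On this set, apart from $O(1)$ points, $R$ is two-to-one if $m=2$ and injective if $m=3$. So for all $y\geq0$,
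\begin{equation}\label{eq_values}
\#\{t\in\Z\cap R(\Q):|t|\leq y\}=\gamma y^{1/m}+O(1),
\end{equation}
where $\gamma=\rho|\lambda|^{-1/2}$ if $m=2$ and $\gamma=2\rho|\lambda|^{-1/3}$ if $m=3$.

Let $V$ be the density of the image under $\ell$ of Lebesgue measure on $[-1,1]^n$. It is bounded, compactly supported and even, and it is nonincreasing on $[0,\infty)$ by the Brunn--Minkowski inequality. Counting lattice points in a convex set shows that $\ell$ takes each integer value $t$ at $N^{n-1}V(t/N)+O(N^{n-2})$ integral points of $[-N,N]^n$. Partial summation with \eqref{eq_values} now gives $T(M;N)=c(M)N^{n-1+1/m}+O(N^{n-1})$, where
\[c(M)=\frac{\gamma}{m}\int_0^\infty V(y)y^{\frac1m-1}\,dy=\frac{\gamma}{2m}\int_{[-1,1]^n}|\ell(\bx)|^{\frac1m-1}\,d\bx.\]
Theorem \ref{thm_Q} follows from Theorem \ref{thm_K}, with $c_m(F)$ equal to the sum of $c(M_i)$ over the $M_i$ of degree $m$.
\end{proof}

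\section{The theory of the complete sums}\label{sec_complete}

Throughout this section $p$ is a prime that is large in terms of $D$, and implied constants depend only on $D$. Let $f\in\F_p[X_1,X_2]$ be squarefree of degree $e\leq D$, and suppose that its two partial derivatives are linearly independent. For $\bh\in\F_p^2$ define
\[\Theta(\bh)=\frac1p\sum_{\bx\in\F_p^2}\chi(f(\bx))\psi(\bh\cdot\bx).\]
Let $\Theta^*$ agree with $\Theta$ for $\bh\neq0$, and put $\Theta^*(0)=0$.

\begin{prop}\label{prop_local}
We have $\Theta(0)\ll p^{1/2}$, $\Theta^*(\bh)\ll1$ for all $\bh$, and $\|\Theta^*\|_{U^5}^{32}\ll1/p$.
\end{prop}

Following Hooley \cite{Hoo82} and Katz \cite{Kat80}, we fibre each sum by the value of its phase and use tameness. A lisse $\Q_3$-sheaf of rank $k$ on a curve is tame when $p>3^k$. Indeed, the image of wild inertia is a pro-$p$ subgroup of $\GL_k(\Z_3)$, so it embeds in $\GL_k(\F_3)$, whose order is prime to $p$.

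This applies to the sheaves $\cH^i=R^i\mu_!\cL_{\chi(g)}$ of Lemma \ref{lem_QST}, since $\cL_{\chi(g)}$ has coefficients in $\Q_3$. Thus $\cH^i\otimes\cL_\psi$ is totally wild at infinity. By Deligne's theorem and the Euler--Poincar\'e formula, we obtain
\begin{equation}\label{eq_tame}
H^2_c(\A^1_{\overline{\F}_p},\cH^i\otimes\cL_\psi)=0,\qquad\sum_{c\in\F_p}t_{\cH^i}(c)\psi(c)\ll p^{(i+1)/2},
\end{equation}
where $t_{\cH^i}$ is the trace function.

\subsection{Pointwise bounds}

\begin{lem}\label{lem_pointwise}
If $\bh\neq0$, then $H^i_c(\A^2_{\overline{\F}_p},\cL_{\chi(f)}\otimes\cL_{\psi(\bh\cdot\bX)})=0$ for $i\geq3$, and $\Theta(\bh)\ll1$. Also $\Theta(0)\ll p^{1/2}$.
\end{lem}

\begin{proof}
Let $\mu(\bx)=\bh\cdot\bx$. The derivative of $f$ along the fibres of $\mu$ is not identically zero. As $f$ is squarefree and $p>D$, its restriction to all but $O(1)$ geometric fibres is nonconstant and separable. So $R^2\mu_!\cL_{\chi(f)}$ has finite support. The Leray spectral sequence and \eqref{eq_tame} now show that the cohomology vanishes in degrees $i\geq3$. The bound for $\Theta(\bh)$ follows from \eqref{eq_tame} for $i\leq1$, since the $O(1)$ points in the support of $R^2\mu_!\cL_{\chi(f)}$ contribute $O(p)$ to $p\Theta(\bh)$. The bound for $\Theta(0)$ follows by applying Weil's estimate on the same fibres.
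\end{proof}

\subsection{Absence of polynomial phases}
A linear change of variables in $f$ induces one in $\Theta$, and this does not affect Proposition \ref{prop_local}. So we may and do assume that
\begin{equation}\label{eq_monic}
\text{the coefficient of $X_2^e$ in $f$ is nonzero.}
\end{equation}
Some such choice is needed in the next lemma: for $f=X_2+X_1^2$, the function $\Theta(t,1)$ is a quadratic phase.

\begin{lem}\label{lem_nophase}
For every $R\in\F_p[T]$ of degree at most $4$,
\[\sum_{t\in\F_p}\Theta(t,1)\psi(-R(t))\ll p^{1/2}.\]
\end{lem}

\begin{proof}
If $R=\alpha T+\beta$, the sum is $\psi(-\beta)\sum_{x_2}\chi(f(\alpha,x_2))\psi(x_2)$, and Weil's estimate applies. Suppose then that $j=\deg R\geq2$, and put
\[g(X,T,C)=f\big(X,\ C+R(T)-TX\big).\]
After the substitution $c=x_2+tx_1-R(t)$, we must prove that
\begin{equation}\label{eq_threedim}
\sum_{c}\psi(c)\sum_{x,t}\chi(g(x,t,c))\ll p^{3/2}.
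\end{equation}

As a polynomial in $X$, $g$ has degree $e$, and its leading coefficient is a nonzero polynomial in $T$ alone. Let $V$ be the open subset of the $(T,C)$-plane on which this coefficient and $\disc_Xg$ are nonzero. We claim that the projection $\rho:V\to\A^1$ to the $C$-line is surjective.

Fix $c\in\overline{\F}_p$. The map $(X,T)\mapsto(X,c+R(T)-TX)$ is \'etale away from the curve $X=R'(T)$. Since $f$ is squarefree, the only possible repeated factor of $g(X,T,c)$ is $X-R'(T)$. But $R'$ has degree $j-1$ and $R-TR'$ has degree $j$. By \eqref{eq_monic}, the polynomial
\[g(R'(T),T,c)=f\big(R'(T),\ c+R(T)-TR'(T)\big)\]
has degree exactly $ej$, and in particular is nonzero. So $g(X,T,c)$ is squarefree. As $e<p$, it is separable in $X$ over $\overline{\F}_p(T)$, and the claim follows.

Let $\mu:\A^3\to\A^1$ be the projection to $C$, and let $\cH^i=R^i\mu_!\cL_{\chi(g)}$. The inner sum in \eqref{eq_threedim} is $\sum_i(-1)^it_{\cH^i}(c)$. We have $\cH^4=0$, because every $g(X,T,c)$ is squarefree and nonconstant. The terms with $i\leq2$ are acceptable by \eqref{eq_tame}. We will show that $\cH^3$ is geometrically constant on a dense open set, and hence on its whole lisse locus. Then $t_{\cH^3}$, which is everywhere $O(p^{3/2})$, is constant outside $O(1)$ points, and \eqref{eq_threedim} follows.

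Let $\pi:\A^1\times V\to V$ be the projection that forgets $X$. The locus $g=0$ is finite \'etale over $V$, and $\cL_{\chi(g)}$ is tame. So $\cR=R^1\pi_!\cL_{\chi(g)}$ is lisse on $V$, of rank $e-1$, and the other direct images vanish. The complement of $\A^1\times V$ meets each fibre of $\mu$ in dimension at most $1$. By excision, $\cH^3$ is therefore a quotient of $\cW=R^2\rho_!\cR$.

The geometric generic stalk of $\cW(1)$ is the space of coinvariants of $\cR$ under the fundamental group of the geometric generic fibre of $\rho$. The fundamental group of the generic fibre surjects onto $\pi_1(V)$. So these coinvariants define a lisse quotient $\mathcal Q$ of $\cR$ on all of $V$, which agrees with $\rho^*\cW(1)$ over a dense open subset of the $C$-line.

Given $c_0\in\overline{\F}_p$, choose $t_0$ with $(t_0,c_0)\in V$. Restricting $\mathcal Q$ to the line $T=t_0$ shows that the generic stalk of $\cW$ is unramified at $c_0$. It is also tame at infinity. Since $\A^1_{\overline{\F}_p}$ has trivial tame fundamental group, $\cW$ is geometrically constant on a dense open set, and so is its quotient $\cH^3$.
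\end{proof}

\subsection{Proof of Proposition \ref{prop_local}}
Only the Gowers norm remains. Put $\theta(t)=\Theta(t,1)$. Let $\cF$ be the second direct image with compact support of $\cL_{\chi(f)}\otimes\cL_{\psi(TX_1+X_2)}$ on the $T$-line. By Lemmas \ref{lem_QST} and \ref{lem_pointwise}, $\cF$ is bounded and $\theta=p^{-1}t_{\cF}+O(p^{-1/2})$.

On the lisse locus of $\cF(1)$, take the semisimplification of the weight $0$ part, and let $\varphi$ be the trace function of its middle extension. Then $\theta-\varphi$ is $O(1)$ everywhere and $O(p^{-1/2})$ outside $O(1)$ points. A bounded function supported on $O(1)$ points has $U^5$ norm $O(p^{-1/32})$. So Lemma \ref{lem_FKM} gives
\[\theta=\theta_0+\sum_j\beta_j\psi(R_j),\qquad\|\theta_0\|_{U^5}\ll p^{-1/32},\]
and we may assume that no two $R_j$ differ by a constant. Multiply by $\psi(-R_i)$ and average. Lemma \ref{lem_nophase} and Weil's estimate yield $|\beta_i|\ll p^{-1/32}+p^{-1/2}\max_j|\beta_j|$. Hence all $\beta_i\ll p^{-1/32}$, and $\|\theta\|_{U^5}^{32}\ll1/p$.

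Replacing $\psi(y)$ by $\psi(ay)$ replaces $\theta(t)$ by $\Theta(at,a)$. So $\|\Theta^*(\cdot,a)\|_{U^5}^{32}\ll1/p$ for every $a\neq0$, while for $a=0$ this quantity is $O(1)$. Finally, apply the Gowers--Cauchy--Schwarz inequality in the first coordinate and H\"older's inequality in the second:
\[\|\Theta^*\|_{U^5}^{32}\leq\E_{a\in\F_p}\E_{\mathbf b\in\F_p^5}\prod_{\omega\in\{0,1\}^5}\|\Theta^*(\cdot,a+\omega\cdot\mathbf b)\|_{U^5}\leq\E_a\|\Theta^*(\cdot,a)\|_{U^5}^{32}\ll\frac1p.\]
This completes the proof. \qed

\section{Sieving with composite moduli to prove Theorem \ref{thm_square}}\label{sec_sieve}

Put $z=N^{1/82}$. In this section a \emph{prime} $\pi$ is a generator of a principal prime ideal of $\OK$ whose norm is a rational prime in $[z,2z]$. We take one generator for each such ideal, chosen by the unit theorem so that all its conjugates have absolute value $\asymp z^{1/\kappa}$. By the prime ideal theorem for the principal class, there are $\asymp z/\log z$ primes when $z$ is large.

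We work in $(K\otimes\R)^2$, with the pairing $\langle\bx,\bh\rangle=\Tr(x_1h_1+x_2h_2)$. The lattice dual to $\OK^2$ is $\Gamma=\mathfrak d^{-1}\times\mathfrak d^{-1}$, where $\mathfrak d$ is the different. Let $\cB(y)$ be the ball of radius $y^{1/\kappa}$ about $0$. For $y\geq1$ it contains $\asymp y^2$ points of either lattice. If $q$ is a product of $b=O(1)$ primes, then each residue class of either lattice modulo $q$ meets any translate of $\cB(z^b)$ in $O(1)$ points.

\subsection{Step 1: a form of H\"older's inequality}
The following lemma lets us use averages over complete residue systems in place of pointwise bounds for differenced sums.

\begin{lem}\label{lem_blocks}
Let $\Gamma'$ be $\Gamma$ or $\OK^2$, let $r$ be a product of $40$ distinct primes, and let $1\leq b\leq40$ be an integer. For $\pi\mid r$, let $\phi_\pi$ be a nonnegative function on $\Gamma'/\pi\Gamma'$. If $\mathcal A$ is the set of points of $\Gamma'$ in a translate of $\cB(z^b)$, then
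\[\sum_{\bu\in\mathcal A}\prod_{\pi\mid r}\phi_\pi(\bu)^{b/40}\ll z^{2b}\prod_{\pi\mid r}(\E\phi_\pi)^{b/40}.\]
\end{lem}

\begin{proof}
Arrange the primes in a cycle, and let $I$ run over the $40$ runs of $b$ consecutive primes. Each prime lies in $b$ runs. By H\"older's inequality, the left side is at most
\[\prod_I\Big(\sum_{\bu\in\mathcal A}\prod_{\pi\in I}\phi_\pi(\bu)\Big)^{1/40}.\]
Each residue class modulo $\prod_{\pi\in I}\pi$ contains $O(1)$ points of $\mathcal A$. By the Chinese remainder theorem, the inner sum is $\ll z^{2b}\prod_{\pi\in I}\E\phi_\pi$.
\end{proof}

\subsection{Step 2: differencing}
By a \emph{weight} we mean a function $w(\bh)=w_0(z^{-28/\kappa}\bh)$, where $w_0$ is smooth, is supported in a ball of radius $O(1)$ about $0$, and has derivatives of each order $k$ bounded by $O_k(1)$. Its support contains $O(z^{56})$ points of $\Gamma$.

\begin{prop}\label{prop_vdC}
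Let $q$ be a product of $110$ distinct primes. For $\pi\mid q$, let $T_\pi$ be a function on $\Gamma/\pi\Gamma$ with $|T_\pi|\leq1$ and $\|T_\pi\|_{U^5}^{32}\ll1/z$. Then for any weight $w$,
\[\sum_{\bh\in\Gamma}w(\bh)\prod_{\pi\mid q}T_\pi(\bh)\ll z^{55}.\]
\end{prop}

\begin{proof}
Put $b_j=2^{5-j}$ for $2\leq j\leq5$. Write $q=rs_2s_3s_4$, where $r$ has $40$ prime factors and $s_j$ has $28-b_j$; note that $40+20+24+26=110$. Put $q_2=r$ and $q_{j+1}=q_js_j$. We prove by induction on $j$ that, for all weights $w$ and \emph{all} functions $T_\pi$ bounded by $1$,
\begin{equation}\label{eq_induction}
\sum_{\bh\in\Gamma}w(\bh)\prod_{\pi\mid q_j}T_\pi(\bh)\ll z^{56}\prod_{\pi\mid r}\Big(\|T_\pi\|_{U^j}^{2^j}\Big)^{b_j/40}.
\end{equation}
The case $j=5$ gives the proposition.

For $j=2$, expand the product in additive characters modulo $r$ and apply Poisson summation. The sum is
\[\ll z^{56}\sum_{\bfm\in\OK^2}\big(1+z^{-12/\kappa}|\bfm|\big)^{-2\kappa-1}\prod_{\pi\mid r}|\widehat{T_\pi}(\lambda_\pi\bfm)|,\]
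where $\lambda_\pi$ is the inverse of $r/\pi$ modulo $\pi$. Cover space by translates of $\cB(z^{12})$ with bounded overlap. On each of them apply Lemma \ref{lem_blocks} with $b=12$ and $\phi_\pi(\bfm)=|\widehat{T_\pi}(\lambda_\pi\bfm)|^{10/3}$. Since $\prod_{\pi\mid r}(\Nm\pi)^{2\cdot 3/10}\asymp z^{24}$, the result is $\ll z^{56}\prod_{\pi\mid r}\|\widehat{T_\pi}\|_{\ell^{10/3}}$. By interpolation and Parseval's identity,
\[\|\widehat{T_\pi}\|_{\ell^{10/3}}\leq\|\widehat{T_\pi}\|_{\ell^2}^{1/5}\|\widehat{T_\pi}\|_{\ell^4}^{4/5}\leq\big(\|T_\pi\|_{U^2}^4\big)^{8/40}.\]
This proves \eqref{eq_induction} for $j=2$.

Assume \eqref{eq_induction} for some $j\leq4$, and let $\Sigma$ be its left side for $j+1$. Write $s=s_j$ and $\mathcal U=\Gamma\cap\cB(z^{b_j})$. For $\bu\in\mathcal U$ we have $|s\bu|\ll z^{28/\kappa}$, and the factors $T_\pi$ with $\pi\mid s$ are invariant under translation by $s\bu$. Hence
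\[\Sigma=\sum_{\bh}\prod_{\pi\mid s}T_\pi(\bh)\cdot\E_{\bu\in\mathcal U}\,w(\bh+s\bu)\prod_{\pi\mid q_j}T_\pi(\bh+s\bu),\]
and only $O(z^{56})$ values of $\bh$ contribute. By the Cauchy--Schwarz inequality,
\[|\Sigma|^2\ll z^{56}\,\E_{\bu,\bu'\in\mathcal U}\Big|\sum_{\bh}\Delta_{s(\bu-\bu')}w(\bh)\prod_{\pi\mid q_j}\Delta_{s(\bu-\bu')}T_\pi(\bh)\Big|.\]
The function $\Delta_{s(\bu-\bu')}w$ is again a weight, so the inductive hypothesis gives
\[|\Sigma|^2\ll z^{112}\,\E_{\bu,\bu'\in\mathcal U}\prod_{\pi\mid r}\Big(\|\Delta_{s(\bu-\bu')}T_\pi\|_{U^j}^{2^j}\Big)^{b_j/40}.\]
For fixed $\bu'$, apply Lemma \ref{lem_blocks} with $b=b_j$ and $\phi_\pi(\bu)=\|\Delta_{s(\bu-\bu')}T_\pi\|_{U^j}^{2^j}$. As $s$ is invertible modulo each $\pi\mid r$, we have $\E\phi_\pi=\|T_\pi\|_{U^{j+1}}^{2^{j+1}}$. Taking square roots proves \eqref{eq_induction} for $j+1$.
\end{proof}

\subsection{Step 3: Proof of Theorem \ref{thm_square}}
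Put $\Lambda=\log(N\|f\|)$. Since $N^2=N^{109/82}z^{55}$, the theorem is trivial if $z\ll\Lambda$. So we may assume that $z\geq C\Lambda$ for a large constant $C$.

Choose $\ba,\bw\in\Z^2$ of size $O(1)$ so that $f(\ba+T\bw)$ is separable of degree $\deg f$. The partial derivatives of $f$ are linearly independent, so their coefficient matrix has a nonzero $2\times2$ minor. Let $\beta$ be the product of this minor with the leading coefficient and the discriminant of $f(\ba+T\bw)$. If $\pi\nmid\beta$, the reduction of $f$ modulo $\pi$ satisfies the hypotheses of \S\ref{sec_complete}. Only $O(\Lambda/\log z)$ primes divide $\beta$. So we can choose disjoint sets $\cP_1,\ldots,\cP_{55}$ of primes not dividing $\beta$, all of the same cardinality $\Pi\asymp z/\log z$.

Let $\chi_\pi$ be the quadratic character modulo $\pi$, and let $\chi_q=\prod_{\pi\mid q}\chi_\pi$. Define
\[\sigma_i(\bx)=\Pi+\sum_{\substack{\pi,\pi'\in\cP_i\\ \pi\neq\pi'}}\chi_{\pi\pi'}(f(\bx))\ \geq\ \Big(\sum_{\pi\in\cP_i}\chi_\pi(f(\bx))\Big)^2.\]
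If $\|\bx\|\leq N$ and $f(\bx)$ is a nonzero square, then $f(\bx)$ is divisible by $O(\Lambda/\log z)$ primes, so $\sigma_i(\bx)\geq\Pi^2/4$ for every $i$.

Fix a Schwartz function $W\geq0$ such that $W(N^{-1/\kappa}\bx)\geq1$ whenever $\|\bx\|\leq N$, and such that $\widehat W$ has compact support. Put
\[S(q)=\sum_{\bx\in\OK^2}W(N^{-1/\kappa}\bx)\chi_q(f(\bx)).\]
On expanding $\prod_i\sigma_i$, we find that the count in Theorem \ref{thm_square} is
\begin{equation}\label{eq_sieve}
\ll N+\Pi^{-110}\sum_{\bx}W(N^{-1/\kappa}\bx)\prod_{i=1}^{55}\sigma_i(\bx)\ll N+\sum_{j=0}^{55}\Pi^{j-55}\max_q|S(q)|,
\end{equation}
where in the $j$th term $q$ is a product of $2j$ distinct primes from $\bigcup_i\cP_i$. We claim that for such $q$,
\begin{equation}\label{eq_Sq}
S(q)\ll N^2z^{-j}.
\end{equation}
Given this, \eqref{eq_sieve} is $\ll N^2z^{-55}(\log z)^{55}\ll N^{109/82}\Lambda^{55}$, as required.

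By Poisson summation and the Chinese remainder theorem,
\[S(q)=c_K\frac{N^2}{\Nm q}\sum_{\bh\in\Gamma}\widehat W(N^{1/\kappa}\bh/q)\prod_{\pi\mid q}\Theta_\pi(\bh),\]
where $c_K$ is a constant and, with $\lambda_\pi$ now the inverse of $q/\pi$ modulo $\pi$,
\[\Theta_\pi(\bh)=\frac1{\Nm\pi}\sum_{\bx\bmod\pi}\chi_\pi(f(\bx))\,e(\langle\bx,\lambda_\pi\bh/\pi\rangle).\]
Under a linear identification $\Gamma/\pi\Gamma\simeq\F_p^2$, this is the function $\Theta$ of \S\ref{sec_complete}.

Write $\Theta_\pi=\Theta_\pi^*+\Theta_\pi(0)\mathbf 1_{\pi\Gamma}$ and expand the product. The terms correspond to factorizations $q=gq'$, where $g$ collects the primes for which the second summand is chosen. Suppose that $q'$ has $\nu$ prime factors. By Proposition \ref{prop_local}, the corresponding part of the sum over $\bh$ is $O(z^{j-\nu/2})$ times
\[\Sigma(q')=\sum_{\bh\in\Gamma}\widehat W(N^{1/\kappa}\bh/q')\prod_{\pi\mid q'}\Theta_\pi^*(g\bh).\]
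Since $\Nm q\asymp z^{2j}$, the claim \eqref{eq_Sq} will follow if $\Sigma(q')\ll z^{\nu/2}$.

The sum $\Sigma(q')$ has $O(1+z^{2(\nu-82)})$ nonzero terms, each of size $O(1)$. If $\nu\leq109$, then $2(\nu-82)\leq\nu/2$, so the trivial bound suffices. If $\nu=110$, then $g=1$ and $\widehat W(N^{1/\kappa}\bh/q)$ is a weight. By Proposition \ref{prop_local}, the functions $\Theta^*_\pi$, divided by a constant, satisfy the hypotheses of Proposition \ref{prop_vdC}. So $\Sigma(q)\ll z^{55}$. This proves \eqref{eq_Sq}, and hence Theorem \ref{thm_square}. \qed

\section{Triple covers and the proof of Proposition \ref{prop_cubic}}\label{sec_cubic}

We use Salberger's global form \cite{Sal23} of Heath-Brown's determinant method \cite{HB02}, which was applied to covers in \cite{BCSSV}. Points on lines are counted according to the height of the direction, as in \cite{BHS06,CDHNV}. Put $\Lambda=\log(N\|P\|)$.

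\subsection{Step 1: an auxiliary curve}

\begin{lem}\label{lem_aux}
The points counted by $\cN(P;N)$ lie on a plane curve over $K$ of degree $O(k)$, where $k=\lceil\Lambda^{C}N^{1/\sqrt3}\rceil$ and $C\geq1$ is a sufficiently large constant.
\end{lem}

\begin{proof}
It suffices to treat the points with $\disc_YP(\bx)\neq0$. For each, choose a root $y\in\OK$ of $P(Y,\bx)$. There are $s=3\binom{k+2}{2}$ monomials $X_1^{a_1}X_2^{a_2}Y^{i}$ with $a_1+a_2\leq k$ and $i\leq2$, and the mean value of $a_1+a_2$ is $2k/3$. Suppose that their values at some $s$ of our points form a matrix with determinant $\mathcal D\neq0$. Every conjugate of $y$ is at most $e^{O(\Lambda)}$, and $k\geq\Lambda$. Hence
\begin{equation}\label{eq_upper}
\log\Nm\mathcal D\leq\tfrac23ks\log N+O(ks).
\end{equation}

Let $\pfrak$ be a prime ideal of norm $\nu\leq k$ modulo which $P$ is absolutely irreducible. Let $s_\pfrak$ be the number of our $s$ points with $\pfrak\nmid\disc_YP(\bx)$. By the Lang--Weil estimate, the pairs $(\bx,y)$ lie in at most $\nu^2+O(\nu^{3/2})$ classes modulo $\pfrak$.

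Consider a class containing $\mu$ of the $s_\pfrak$ points, one of which is $\bx_0$. By Hensel's lemma, on this class every monomial is a power series in $\bx-\bx_0$ with $\pfrak$-integral coefficients. So any $\mu\times\mu$ minor from the corresponding rows has valuation at least the sum of the degrees of the first $\mu$ monomials in two variables. This sum is $\frac{2\sqrt2}3\mu^{3/2}+O(\mu)$. By Laplace expansion and convexity,
\[v_\pfrak(\mathcal D)\geq\frac{2\sqrt2}{3}\,\frac{s^{3/2}}{\nu}-O\Big(\frac{s^{3/2}}{\nu^{3/2}}+\frac{s^{1/2}(s-s_\pfrak)}{\nu}+s\Big).\]

If $\alpha\in\OK$ is nonzero and $\log\Nm\alpha\ll\Lambda$, then $\sum_{\pfrak\mid\alpha}(\log\Nm\pfrak)/\Nm\pfrak\ll\log\Lambda$. This applies to each value $\disc_YP(\bx)$. By Lemma \ref{lem_Noether}, it also covers the prime ideals at which absolute irreducibility fails. Multiply the last display by $\log\nu$ and sum over $\pfrak$, using Mertens' theorem and $\frac32k^2\leq s\ll k^2$. We obtain
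\[\log\Nm\mathcal D\geq\tfrac{2}{\sqrt3}ks\log k-O(ks\log\Lambda).\]
With \eqref{eq_upper} this gives $\sqrt3\log k\leq\log N+O(\log\Lambda)$, which is false for large $C$.

So some nonzero $A\in K[Y,X_1,X_2]$, of degree at most $2$ in $Y$ and at most $k$ in $X_1,X_2$, vanishes at all our points. Since $P$ is irreducible of degree $3$ in $Y$, the resultant $\Res_Y(P,A)$ is nonzero. It has degree $O(k)$ and vanishes at every one of the points $\bx$.
\end{proof}

\subsection{Step 2: Proof of Proposition \ref{prop_cubic}}
Consider the $K$-irreducible components of the curve in Lemma \ref{lem_aux}. A component of degree $\delta\geq2$ that is not geometrically irreducible has at most $\delta^2$ rational points, by B\'ezout's theorem. To the other components of degree $\delta\geq2$ we apply Lemma \ref{lem_BCK}. For $2\leq\delta\ll k$ we have $\delta N^{1/\delta}\ll N^{1/2}+k\ll k$. So all these components together contribute $\ll k^2(\log N)^{O(1)}$.

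There remain $O(k)$ lines. Those with at most one integral point $\|\bx\|\leq N$ contribute $O(k)$. Any other line has an equation with coefficients of height $N^{O(1)}$. If $P$ is absolutely irreducible on such a line, we parametrize the line by one of the coordinates and clear denominators. Lemma \ref{lem_PS} then gives $O(\Lambda^6N^{1/3})$ points.

We claim that in each $K$-rational direction there are only $O(1)$ lines on which $P$ is not absolutely irreducible. Let $\ell$ be a nonzero linear form over $K$, and let $M=K(X_1,X_2)[Y]/(P)$. If $K(\ell)$ had a proper finite extension inside $M$, that extension would generate $M$ over $K(X_1,X_2)$, because $3$ is prime. Then $M$ would be cylindrical. So $M$ is regular over $K(\ell)$, which means that $P$ is absolutely irreducible on the generic line $\ell=c$. The claim now follows from Lemma \ref{lem_Noether}; compare \cite[Thm.~4.2]{BPW26}.

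For a direction $\bv\in\OK^2\setminus\{0\}$, let $\mathfrak a=(v_1,v_2)$, and let $\Ht(\bv)=(\Nm\mathfrak a)^{-1}\prod_\sigma\max_i|\sigma v_i|$ be its projective height, where $\sigma$ runs over the embeddings of $K$. The integral points on a line in this direction through $\bx_0\in\OK^2$ are the points $\bx_0+t\bv$ with $t\in\mathfrak a^{-1}$. If both $\bx_0$ and $\bx_0+t\bv$ have height at most $N$, then $|\sigma t|\ll N^{1/\kappa}/\max_i|\sigma v_i|$ for all $\sigma$. This region splits into $O(1+N/\Ht(\bv))$ boxes in which all differences have norm less than $(\Nm\mathfrak a)^{-1}$, and each box contains at most one $t$. So the line has $O(1+N/\Ht(\bv))$ points.

By Schanuel's theorem there are $O(y^2)$ directions with $\Ht(\bv)\leq y$. If the remaining lines are listed by increasing height of direction, the claim shows that the $i$th has $\Ht(\bv)\gg i^{1/2}$. So these lines contribute $\ll k+Nk^{1/2}$. Altogether,
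\[\cN(P;N)\ll\big(k^2+kN^{1/3}+Nk^{1/2}\big)\Lambda^{O(1)}\ll N^{1+\frac1{2\sqrt3}}\Lambda^{O(1)}.\]
This proves Proposition \ref{prop_cubic}, and so completes the proofs of the results in \S\ref{sec_intro}. \qed

\end{document}
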